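\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ku}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\toba}{\mathfrak B}
\newcommand{\D}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Ss}{\mathcal S}
\newcommand{\bG}{\mathbf G}
\newcommand{\qt}{\widetilde q}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\begin{document}

\title{The structure of pointed Hopf domains of finite growth}
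\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every pointed Hopf domain of finite Gelfand-Kirillov dimension is a generic quantum group over a canonical Hopf subalgebra, with no hypothesis on the group or on the braiding. When the self-braidings involve no root of unity other than $1$, we classify these domains by Cartan data and solvable Poisson groups. In all cases the dimension is an integer, and the affine ones are Noetherian.
\end{abstract}
\maketitle

\section*{Introduction}

Andruskiewitsch and Schneider \cite{AS} characterized a family $U(\D)$ of quantized enveloping algebras as the pointed Hopf domains of finite Gelfand-Kirillov dimension with finitely generated abelian group and positive infinitesimal braiding. Andruskiewitsch and Angiono \cite{AA} replaced ``positive'' by ``generic''. In both theorems the braiding is finite-dimensional and diagonal, and no diagonal entry $q_{ii}$ is a root of $1$. This leaves out enveloping algebras and the other connected Hopf algebras \cite{Z}, the Jordan plane and its relatives \cite{AAH}, the De Concini-Kac quantum groups at roots of $1$, and many of the domains of Goodearl and Zhang \cite{GZ}.

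Here we drop all hypotheses on the group and on the braiding. The role of the $q_{ii}$ is taken by the \emph{labels}, the eigenvalues of a group-like $g$ on the non-trivial $(g,1)$-skew-primitive elements. Let $A$ be a pointed Hopf domain of finite Gelfand-Kirillov dimension over an algebraically closed field of characteristic $0$. We prove the following.
\begin{itemize}
\item There is a largest Hopf subalgebra $H$ of $A$ whose labels are all roots of $1$, and $A$ is a generic quantum group $U(\D,H)$ over $H$. Conversely, every such $U(\D,H)$ is a domain of finite dimension. This is the main Theorem \ref{main}.
\item If no label is a root of $1$, then $H$ is a group algebra. If $1$ is the only root of $1$ among the labels, then $H$ arises from a solvable Poisson algebraic group by quantization, twisting and extension of the group. This classifies $A$ in that range (Corollary \ref{classification}).
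\item For arbitrary labels, $\GK A$ is an integer, and $A$ is Noetherian if it is affine (Corollary \ref{ring}).
\end{itemize}

The last statement holds, without the domain hypothesis, whenever the group is abelian or torsion-free (Theorem \ref{noeth}). For these groups it answers a question of Brown and Gilmartin \cite{BG} and confirms the conjectures in \cite{Z} on integrality and on finiteness of the rank. The closest earlier result is due to Andruskiewitsch, Heckenberger and Vendramin \cite{AHV}. They obtain Noetherianity when the diagram is affine, the braiding is diagonal and the Dynkin diagram avoids a list of exceptions, among them the isolated vertices with label $\pm1$.

We do not obtain a list of the possible $H$ when roots of $1$ other than $1$ occur. Remark \ref{final} gives an example of what such a list must contain.

\medbreak
Our main tool is that a connected graded braided Hopf algebra over an abelian group has the same character as a Nichols algebra of diagonal type, usually of larger rank. Known restrictions on Nichols algebras then apply to it. Those of Rosso \cite{Ro} and of \cite{AA} suffice for the main Theorem, while Theorem \ref{noeth} rests on the work of Heckenberger \cite{H} and of Angiono and Garc\'ia Iglesias \cite{AG}. The passage to Poisson groups uses the quantization of Pulmann and \v Severa \cite{PS}, which extends that of Etingof and Kazhdan \cite{EK}.

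\medbreak
Section \ref{prelim} collects the background, and Section \ref{degen} contains the reduction to Nichols algebras. Section \ref{growth} deals with growth and Noetherianity. The algebras $U(\D,H)$ are constructed in Section \ref{family}, and the Hopf algebras whose only label is $1$ are classified in Section \ref{classical}. The main Theorem is proved in Section \ref{domains}.

\section{Preliminaries}\label{prelim}

\subsection*{Notation}
The field $\ku$ is algebraically closed of characteristic $0$, $\N=\{0,1,\dots\}$, and ``affine'' means finitely generated as an algebra. We use the conventions of \cite{AS,M1,KL}. In particular $\Pc_{g,1}$ is the space of $x$ with $\Delta x=x\otimes1+g\otimes x$.

Throughout, $A$ is a pointed Hopf algebra with group $G=G(A)$ and coradical filtration $(A_n)$. We write $\gr A\simeq R\#\ku G$, where $R$ is the diagram, and $V=R(1)$. Thus $V_g\simeq\Pc_{g,1}(A)/\ku(1-g)$, and $R$ is a graded Hopf subalgebra of the quantum shuffle algebra of $V$.

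Let $\Gamma(A)$ be the subgroup generated by all $g$ with $V_g\ne0$. By \cite{M2}, the link-indecomposable component $A^{(1)}$ containing $1$ is a Hopf subalgebra with group $\Gamma(A)$ and diagram $R$. It is stable under conjugation by $G$, and $A=\bigoplus_t A^{(1)}t$, where $t$ runs over coset representatives.

The algebra $A$ is the directed union of its affine Hopf subalgebras, and $G$ is finitely generated if $A$ is affine \cite[3.4, 3.5]{Z}. If $R$ is affine, then by \cite[Theorem 5.4]{Z}
\begin{equation}\label{zhuang}
\GK A=\GK\gr A=\GK R+\GK\ku G.
\end{equation}
A finitely generated group $G$ with $\GK\ku G<\infty$ is nilpotent-by-finite by Gromov's theorem. Its subgroups are then finitely generated, and $\GK\ku G\in\N$; see \cite[Chapter 11]{KL}.

\subsection*{Labels}
Statements close to the next lemma appear in \cite{AAH,A}.

\begin{lema}\label{locfin}
Assume that $\GK A<\infty$.

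(a). Every finitely generated subgroup $F$ of $G$ acts locally finitely on $V$, on $R$ and, by conjugation, on $A^{(1)}$.

(b). If $G$ is torsion-free, for instance if $A$ is a domain, then $\Gamma(A)$ is abelian.
\end{lema}

\begin{proof}
(a). Let $\Sigma\ni1$ be a finite symmetric generating set of $F$. Suppose that $v\in V_g$ generates an infinite-dimensional $F$-module. Then there are linearly independent elements $v_j\in\Sigma^j\cdot v$, $j\ge1$.

Choose $f\in V^*$ that vanishes on $v_1,\dots,v_{j-1}$ and has $f(v_j)=1$. If $w$ is a monomial in $v_1,\dots,v_{j-1}$, then the skew-derivation $(\id\otimes f)\Delta$ of $R$ kills $w$ and sends $wv_j$ to $w$. By induction, the $2^n$ products $v_{j_1}\cdots v_{j_r}$ with $j_1<\dots<j_r\le n$ are linearly independent. They are words of length at most $n(2n+1)$ in $\Sigma\cup\{v\}$, which contradicts $\GK\gr A\le\GK A<\infty$.

So $F$ acts locally finitely on $V$, hence on $R$, and the elements of $\Gamma(A)$ have finite $F$-orbits. Thus $\gr A^{(1)}$ is locally finite. As $F$ is finitely generated, locally finite modules are closed under extensions, so $A^{(1)}$ is locally finite too.

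(b). If $V_g$ and $V_h$ are non-zero, then by (a) the center of $\langle g,h\rangle$ has finite index. By Schur's theorem the commutator subgroup is finite, hence trivial.
\end{proof}

\begin{defi}
A \emph{label} of $A$ is an eigenvalue of $g$ on $V_g$, for some $g\in G$. We say that $A$ is of \emph{torsion type} if all its labels are roots of $1$, and of \emph{classical type} if they are all equal to $1$.
\end{defi}

\subsection*{Weights}
Let $\Gamma$ be an abelian group. We write $\Lambda=\Gamma\times\widehat\Gamma$ additively. For $\alpha=(g,\chi)$ and $\beta=(h,\eta)$ in $\Lambda$, set
$$q(\alpha)=\chi(g),\qquad \qt(\alpha,\beta)=\chi(h)\eta(g).$$
Then $\qt$ is a symmetric bicharacter, $q(\alpha+\beta)=q(\alpha)q(\beta)\qt(\alpha,\beta)$ and $\qt(\alpha,\alpha)=q(\alpha)^2$.

If $\Gamma$ acts locally finitely on a space $M$, then $M^{(\chi)}$ denotes the generalized eigenspace of $\chi$. If $M$ is also a Yetter-Drinfeld module, then $M[\alpha]=M_g^{(\chi)}$, and $\alpha$ is a \emph{weight} of $M$ when $M[\alpha]\ne0$. The \emph{vertices} of $M$ are its weights, counted with multiplicity. The \emph{label} of a vertex of weight $\alpha$ is $q(\alpha)$. Two distinct vertices are \emph{neighbors} if $\qt$ is not $1$ on their weights. We call $M$ \emph{diagonal} if $\Gamma$ acts semisimply; the vertices are then the elements of a basis.

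Weights can be lifted from $\gr A$ to $A$.

\begin{lema}\label{weights}
Assume that $\GK A<\infty$ and that $G=\Gamma$ is finitely generated abelian. There is a coalgebra projection $p:A\to\ku\Gamma$ that vanishes on $A^{(\chi)}$ for all $\chi\ne\varepsilon$. It defines a coalgebra grading $A=\bigoplus_{\beta\in\Lambda}A[\beta]$ with $\gr A[\beta]=R[\beta]\#\ku\Gamma$. Subcoalgebras $C$, $C'$ stable under conjugation by $\Gamma$ are graded, and every weight of $CC'$ is the sum of a weight of $C$ and a weight of $C'$.
\end{lema}

\begin{proof}
The space $\bigoplus_{\chi\ne\varepsilon}A^{(\chi)}$ is a coideal. The quotient coalgebra has coradical $\ku\Gamma$, so it projects onto $\ku\Gamma$ by \cite[5.4.2]{M1}. This gives $p$.

Let $E$ be a coalgebra graded by $\widehat\Gamma$, and let $f:E\to\ku\Gamma$ be a coalgebra map that vanishes in all degrees $\chi\ne\varepsilon$. Then $E$ is a $\ku\Gamma$-bicomodule. We give the weight $(gh^{-1},\chi)$ to the part of degree $\chi$ with left degree $g$ and right degree $h$. This is a coalgebra grading. The grading induced on the associated graded coalgebra depends only on the restriction of $f$ to the coradical.

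For $(E,f)=(A,p)$ we obtain the required grading. For $E=C\otimes C'$ and $f=p\circ\text{mult}$, the weights of $E$ are those of $\gr C\otimes\gr C'$, and the multiplication $E\to A$ preserves weights.
\end{proof}

\subsection*{Nichols algebras of diagonal type}
We quote two groups of results. The first is Kharchenko's PBW theorem \cite{Kh}; see also \cite[Section 2]{AA}.

\begin{teo}\label{khar}
Let $S$ be a braided Hopf algebra generated by a finite-dimensional diagonal module of primitive elements, and graded by the multidegree in its basis. There are a totally ordered set $L$ of words, containing the letters, and elements $[u]\in S$ of the same multidegree as $u\in L$, with the following properties.

(a). The ordered monomials in the $[u]$, with exponents smaller than certain heights $h(u)\ge2$, form a basis of $S$. Either $h(u)=\infty$, or $h(u)$ is the order of $q(\beta)$, where $\beta$ is the weight of $u$.

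(b). Every $u\in L$ that is not a letter is a product of two words in $L$.

(c). If $u<v$ in $L$, then the braided commutator of $[u]$ and $[v]$ lies in the subalgebra $S_{>u}$ generated by the $[w]$ with $w\in L$, $w>u$.
\end{teo}

\begin{teo}\label{known}
Let $M$ be a finite-dimensional diagonal module with $\GK\toba(M)<\infty$.

(a). {\rm \cite{Ro}, \cite[2.1, 2.11]{AS}.} If two distinct vertices have weights $\alpha$ and $\beta$, and $q(\alpha)$ is $1$ or is not a root of $1$, then $\qt(\alpha,\beta)=q(\alpha)^{-m}$ for some $m\in\N$.

(b). {\rm \cite[Lemma 1.2]{AA}.} If no label is a root of $1$, then $M$ is of Cartan type with Cartan matrix of finite type.

(c). {\rm \cite{AG,H}.} The set $L$ of $\toba(M)$ is finite, and each vertex has at most $7$ neighbors.
\end{teo}

The bound in (c) is read off the tables of \cite{H}. A vertex with $8$ neighbors would give a connected diagram of rank $9$. In that rank only the infinite series occur, and there no vertex has more than $3$ neighbors.

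\section{Degeneration to Nichols algebras}\label{degen}

Let $\Gamma$ be an abelian group. A \emph{connected graded Hopf algebra} is, in this section and the next, a graded Hopf algebra $S=\bigoplus_{n\in\N}S(n)$ of Yetter-Drinfeld modules over $\Gamma$, with $S(0)=\ku$ and $\dim S(n)<\infty$. Its character is
$$\ch S=\sum_{n,\beta}\dim S(n)[\beta]\,X^ne^\beta\in\Z[\Lambda][[X]].$$
Characters are compared coefficientwise. We write $P(S)$ for the space of primitive elements and $I(S)=S^+/(S^+)^2$.

\begin{lema}\label{model}
There is a graded diagonal module $M(S)$, concentrated in positive degrees, such that
$$\ch\toba(M(S))=\ch S,\qquad\ch P(S)\le\ch M(S),\qquad\ch I(S)\le\ch M(S).$$
Its part of degree at most $n$ is determined by $\ch S$ modulo $X^{n+1}$.
\end{lema}

\begin{proof}
Let $T$ be a connected graded Hopf algebra. Passing to the graded object associated to a Hopf filtration that is finite in each degree preserves $\ch T$. It does not decrease $\ch P(T)$, because symbols of primitive elements are primitive. We use two such operations, always keeping the original grading.

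Let $T^c$ be associated to the coradical filtration. The subalgebra of $T^c$ generated by $P(T)$ is $\toba(P(T))$, and $P(T)$ embeds in $I(T^c)$.

Next, the graded algebra associated to the powers of $T^+$ is generated by the primitive subspace $I(T)$. Choose a homogeneous basis of $I(T)$ whose initial segments span Yetter-Drinfeld submodules. Filter by the multidegree in this basis, ordered lexicographically from the right, as in \cite{AAH}. The resulting Hopf algebra $T^d$ is multigraded and is generated by a diagonal module of primitive elements with the character of $I(T)$.

Put $S_0=S^d$ and $S_{k+1}=(S_k^c)^d$. Then $\ch P(S_0)$ dominates both $\ch P(S)$ and $\ch I(S)$, and
$$\ch P(S_k)\le\ch I(S_k^c)\le\ch P(S_{k+1})\le\ch S .$$
So $\ch P(S_k)$ stabilizes in each degree. Let $M(S)$ be the diagonal module whose character is the limit. Fix $n$. For large $k$ the first inequality is an equality in degrees at most $n$. In those degrees $S_k^c$ is therefore generated by $P(S_k)$ and agrees with $\toba(P(S_k))$. Hence $\ch\toba(M(S))=\ch S$.

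The last claim follows by induction on $n$. Indeed, in degree $n$, the character of $\toba(M)$ is that of $M$ plus a term that depends only on the lower degrees of $M$.
\end{proof}

\begin{cor}\label{bound}
Let $S$ be affine with $\GK S<\infty$. Any finite set of vertices of $M(S)$ spans a module $M'$ with $\GK\toba(M')\le\GK S$. At most $\GK S$ vertices have a label that is $1$ or is not a root of $1$.
\end{cor}

\begin{proof}
The dimension of an affine connected graded algebra is the growth of its Hilbert series, and $\ch\toba(M')\le\ch S$. By Theorem \ref{khar} (a), each vertex with such a label has infinite height.
\end{proof}

Suppose that $\GK A<\infty$ and that $G$ is finitely generated abelian. By Lemma \ref{locfin}, $R$ is the directed union of its affine connected graded Hopf subalgebras $S$, and $P(S)=S\cap V$. Hence Theorem \ref{known} and the bound of Corollary \ref{bound} apply to the vertices of $V$, whether or not $V$ is diagonal.

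\section{Growth and Noetherianity}\label{growth}

Let $M$ be a diagonal module, and let $\Lambda_M$ be the group generated by its weights. We call $\beta\in\Lambda_M$ \emph{odd} if $q(\beta)=-1$ and $\qt(\beta,\Lambda_M)=1$. A sum of two odd elements is not odd.

\begin{lema}\label{odd}
Assume that $\Lambda_M$ is finitely generated, and that $\GK\toba(M')$ is bounded as $M'$ runs over the spans of finite sets of vertices. Then all but finitely many vertices have odd weight.
\end{lema}

\begin{proof}
Choose finitely many vertices whose weights generate $\Lambda_M$. By Theorem \ref{known} (c) they have finitely many neighbors. The weight $\beta$ of any other vertex satisfies $\qt(\beta,\Lambda_M)=1$, so $q(\beta)^2=1$. As in Corollary \ref{bound}, only finitely many vertices have label $1$.
\end{proof}

\begin{prop}\label{finitePBW}
Let $S$ be an affine connected graded Hopf algebra with $\GK S<\infty$. Then $S$ is Noetherian, $\GK S\in\N$ and $\dim M(S)<\infty$.
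\end{prop}

\begin{proof}
{\it Step I}. For $\mu=(n,\beta)$ with $n>0$, put $y=X^ne^\beta$. Let $f_\mu=1+y+\dots+y^{N-1}$ if $q(\beta)$ has finite order $N>1$, and $f_\mu=(1-y)^{-1}$ otherwise. By induction on the degree, there is a unique factorization $\ch S=\prod f_\mu^{m_\mu}$ with $m_\mu\in\Z$.

Write $M(S)=M_0\oplus M_1$, where $M_1$ is spanned by the vertices of odd weight. By Lemma \ref{odd}, $M_0$ is finite-dimensional. A vertex of $M_1$ has no neighbors, so it contributes a single factor $f_\mu=1+y$ to $\ch\toba(M(S))$. A PBW generator of degree and weight $\mu$ contributes $f_\mu$, or $f_\mu f_{N\mu}$ if its label has order $N>1$ and its height is infinite. By Theorem \ref{known} (c), $\toba(M_0)$ contributes finitely many factors. So $m_\mu\ne0$ for only finitely many $\mu$ whose weight is not odd.

\medbreak
{\it Step II}. Apply Theorem \ref{khar} to $S^d$. We claim that its set $L$ is finite. By Step I and uniqueness of the factorization, there is $c$ such that every $u\in L$ of degree greater than $c$ has odd weight and is not a letter. Such a $u$ is a product of two words of $L$. Their weights are not both odd, so one of them has degree at most $c$.

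If $L$ were infinite, then descending from words of arbitrarily large degree we would find a word of $L$ with degree in each interval $(jc,(j+1)c]$, $j\in\N$. The square-free monomials in the first $n$ of them would be $2^n$ linearly independent elements of degree at most $cn^2$. This contradicts $\GK S<\infty$.

\medbreak
{\it Step III}. Now $\ch S$ is a finite product of factors $f_\mu$. Hence $M_1$ is finite-dimensional, and $\GK S$ is the number of $u\in L$ of infinite height.

Let $B=S^d_{>u}$. Theorem \ref{khar} (c) and the braided Leibniz rule give $B+[u]B=B+B[u]$. By \cite[1.2.10]{MR}, the algebra generated by $B$ and $[u]$ is Noetherian if $B$ is. By descending induction on $u$, $S^d$ is Noetherian. The filtrations leading from $S$ to $S^d$ are finite in each degree, so $S$ satisfies the ascending chain condition on graded one-sided ideals. Thus $S$ is Noetherian.
\end{proof}

\begin{teo}\label{noeth}
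Let $A$ be a pointed Hopf algebra with $\GK A<\infty$ and $\Gamma(A)$ abelian; the latter holds if $G$ is abelian or torsion-free. Then $\GK A=\GK\gr A$ is an integer. If $A$ is affine, then its diagram is affine, and both $\gr A$ and $A$ are Noetherian.
\end{teo}

\begin{proof}
Taking the supremum over affine Hopf subalgebras, we may assume that $A$ is affine. By Lemma \ref{locfin} there is a finite-dimensional $G$-stable subcoalgebra $C\subset A^{(1)}$ that generates $A$ together with $G$. Put
$$F_n=\sum_{i_1+\dots+i_r\le n}(C\cap A_{i_1})\cdots(C\cap A_{i_r})\,\ku G.$$
This is a Hopf filtration with $F_0=\ku G$, and each $F_n$ is a finitely generated right $\ku G$-module. Hence $\gr_FA=S\#\ku G$, where $S$ is an affine connected graded Hopf algebra over $\Gamma(A)$ with $\GK S<\infty$. By Proposition \ref{finitePBW}, $\dim M(S)<\infty$.

Consider the bigraded Hopf algebra $S'\#\ku G$ associated to the two filtrations $(F_n)$ and $(A_m)$, and grade $S'$ by $n$. On the one hand, $S'\#\ku G$ is associated to a filtration of $\gr_FA$ that is finite in each degree. So $\ch S'=\ch S$, hence $M(S')\simeq M(S)$, and $S'$ is affine by Lemma \ref{model}. On the other hand, $S'\#\ku G$ is associated to an ascending filtration of $\gr A$. So $\gr A$ is affine, and by local finiteness $R$ is affine.

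By Proposition \ref{finitePBW}, $R$ is Noetherian and $\GK R\in\N$. Since $G$ is polycyclic-by-finite, $R\#\ku G$ and $A$ are Noetherian \cite[1.5.12, 1.6.9]{MR}. The claim on the dimension follows from \eqref{zhuang}.
\end{proof}

\section{Quantum groups over a Hopf algebra}\label{family}

In this section $H$ is a pointed Hopf domain with $\GK H<\infty$, and $G=G(H)$.

\begin{defi}\label{datum}
A \emph{generic datum over $H$} is a pair $\D=(W,\lambda)$, where $W$ is a Yetter-Drinfeld module over $H$ and $\lambda:W\otimes W\to\ku$ is $H$-linear, such that $W$ has a basis $x_1,\dots,x_\theta$, $\theta\ge0$, with the following properties.
\begin{enumerate}
\item The coaction is $x_i\mapsto g_i\otimes x_i$ with $g_i\in G$, and $g_i\cdot x_j=q_{ij}x_j$. No $q_{ii}$ is a root of $1$, and $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type.
\item The lines $\ku x_i$ are stable under $H^{(1)}$ and are permuted by $G$.
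\item The scalars $\lambda_{ij}=\lambda(x_i\otimes x_j)$ satisfy $\lambda_{ji}=-q_{ji}\lambda_{ij}$. They vanish if $i\sim j$, that is, if $i$ and $j$ lie in the same component of the Dynkin diagram.
\end{enumerate}
We define $U(\D,H)$ as the quotient of $T(W)\#H$ by the relations
\begin{align}
(\ad x_i)^{1-a_{ij}}x_j&=0, && i\ne j,\ i\sim j,\label{serre}\\
x_ix_j-q_{ij}x_jx_i&=\lambda_{ij}(1-g_ig_j), && i\not\sim j.\label{link}
\end{align}
\end{defi}

For $H$ the group algebra of a free abelian group of finite rank, this is the algebra $U(\D)$ of \cite{AS}, after rescaling the $x_i$. Linking relations over general Hopf algebras were studied by Masuoka \cite{Ma}. Let $\Phi^+$ be the set of positive roots of $(a_{ij})$, let $P=|\Phi^+|$, and let $b^a$, $a\in\N^P$, be the ordered monomials in the root vectors of \cite[Section 4]{AS}.

\begin{teo}\label{construction}
The algebra $U=U(\D,H)$ is a pointed Hopf algebra, and the $b^a$ form a basis of $U$ as a right $H$-module. The graded algebra associated to the filtration by degree in $W$ is $\toba(W)\#H$. Moreover $U$ is a domain, and $\GK U=\GK H+P$.
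\end{teo}

\begin{proof}
{\it Step I}. The defining relations are skew-primitive \cite[2.1]{AS}, so $U$ is a pointed Hopf algebra. We show that their span is stable under $\ad H$.

Let $G_0\le G$ be the subgroup that fixes each line $\ku x_i$, and let $H_0=H^{(1)}G_0$. Then $H_0$ acts on $x_i$ by a character $\chi_i$. These characters commute under convolution, because the braiding is $H$-linear. So every multihomogeneous element of $T(W)$ is an eigenvector of $H_0$. If $\lambda_{ij}\ne0$, then $\chi_i\chi_j=\varepsilon$, and the Yetter-Drinfeld condition for $x_i\otimes x_j$ says that $g_ig_j$ commutes with $H_0$. Hence each relation is an eigenvector of $\ad H_0$. Finally, $G$ preserves the braiding and $\lambda$, so it permutes the relations up to scalars.

\medbreak
{\it Step II}. The $g_i$ commute, by the Yetter-Drinfeld condition, so they generate a free abelian group $\Gamma'$. If $\lambda_{ij}\ne0$, then $\chi_i(g_ig_j)=q_{ii}^2\ne1$, so $g_ig_j\ne1$. Thus $\D$ restricts to a datum $\D'$ over $\Gamma'$ in the sense of \cite{AS}.

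Let $\Gamma_1\le\Gamma'$ be generated by the $g_ig_j$ with $\lambda_{ij}\ne0$. Let $T_1=T(W)\#\ku\Gamma_1$, and let $J_1$ be the ideal of $T_1$ generated by the relations. By Step I both are stable under $\ad H$. Hence $J_1H$ is a two-sided ideal of $T(W)\#H=T_1\otimes_{\ku\Gamma_1}H$, and $U=(T_1/J_1)\otimes_{\ku\Gamma_1}H$. The same holds with $\ku\Gamma'$ in place of $H$. Therefore
$$U=U(\D')\otimes_{\ku\Gamma'}H .$$
By \cite[Theorem 4.3]{AS} and its proof, the $b^a$ form a basis of $U(\D')$ over $\ku\Gamma'$, and $\toba(W)$ is presented by \eqref{serre} and \eqref{link} with $\lambda=0$. This gives the basis and the associated graded algebra.

\medbreak
{\it Step III}. Let $C\subset H$ be a finite-dimensional subcoalgebra containing $1$ and the $g_i$. Then $CW\subset WC$. Let $B_n$ be the span of the $b^a$ of degree at most $n$. Each use of the right side of \eqref{link} lowers the degree by $2$ and produces at most one factor $g_ig_j$, so $W^m\subset B_mC^m$. Hence
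$$(C+W)^n\subset B_nC^n\subset(C+W)^{2n}.$$
Since $\dim B_n$ grows like $n^P$, we get $\GK U=\GK H+P$.

\medbreak
{\it Step IV}. It remains to show that $T=\toba(W)\#H$ has no homogeneous zero divisors. We compare multiplicities, in the manner of \cite{ATV}. Let $t_1,\dots,t_r$ represent the cosets of $G_0$ in $G$, so that $H=\bigoplus_f t_fH_0$. Both $H$ and $H_0$ are Ore domains, being domains of finite Gelfand-Kirillov dimension. A right $H$-module of rank $\rho$ has rank $r\rho$ over $H_0$.

The $t_fb^a$ form a basis of the right $H_0$-module $T$. For $h\in H_0$ we have $hb^a=b^a\tau_a(h)$, where $\tau_a$ is a winding automorphism of $H_0$. By Step VI in the proof of \cite[Theorem 4.3]{AS}, $\N^P$ has a total order, compatible with addition, such that $b^ab^{a'}$ is a non-zero multiple of $b^{a+a'}$ plus lower monomials. We order the pairs $(f,a)$ lexicographically.

Let $J$ be a graded right ideal of $T$. Let $L_f$ be the set of $a$ such that $(f,a)$ is the leading exponent of a homogeneous element of $J$. Then $L_f+\N^P\subset L_f$, and the $H_0$-rank of $J(n)$ is the number of leading exponents of degree $n$. By Dickson's lemma and inclusion-exclusion,
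$$p_J(X)=\prod_{\beta\in\Phi^+}\big(1-X^{\operatorname{ht}\beta}\big)\sum_n\operatorname{rank}_{H_0}J(n)\,X^n$$
is a polynomial, and $p_J(1)$ is the number of $f$ with $L_f\ne\emptyset$. Each $J(n)$ is an $H$-module, so $r$ divides the coefficients of $p_J$. Therefore $p_J(1)=r$ whenever $J\ne0$.

Now let $u\ne0$ be homogeneous of degree $m$, with right annihilator $J$. Then $p_T=p_J+X^{-m}p_{uT}$. So $p_J(1)=0$, and $J=0$.
\end{proof}

\section{Hopf algebras of classical type}\label{classical}

\subsection*{Poisson groups}
Let $\bG$ be a connected solvable affine algebraic group with a multiplicative Poisson structure. We call $\bG$ \emph{admissible} if its characters Poisson commute and, for every character $\gamma$, the derivation $\gamma^{-1}\{\gamma,-\}$ of $\Oc(\bG)$ is locally nilpotent. For instance, every unipotent Poisson group is admissible.

A \emph{good filtration} of a Hopf algebra $K$ is an exhaustive Hopf filtration $(F_n)_{n\in\N}$ with the following properties: $F_0=\ku\Gamma$ for a free abelian group $\Gamma$ of finite rank, and $\gr_FK$ is a commutative polynomial algebra over $\ku\Gamma$ in finitely many homogeneous variables. For a Poisson Hopf algebra we also require $\{F_a,F_b\}\subset F_{a+b-1}$.

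\begin{lema}\label{good}
(a). A Hopf algebra $K$ has a good filtration if and only if it is pointed, $\GK K<\infty$, and $G(K)$ is free abelian of finite rank and acts locally unipotently by conjugation. In this case the diagram of $K$ has a $G(K)$-homogeneous filtration whose associated graded algebra is an affine polynomial algebra.

(b). A Poisson Hopf algebra has a good filtration if and only if it is $\Oc(\bG)$ for an admissible $\bG$.
\end{lema}

\begin{proof}
Assume that $K$ has a good filtration, and let $y_1,\dots,y_e\in K$ lift the variables. Then $K$ is a pointed affine domain on which $\Gamma$ acts locally unipotently. Give degree $1$ to the elements of a basis of $\Gamma$ and to their inverses, and multiply the degrees of the $y_i$ by a large integer. This defines a filtration by finite-dimensional subspaces whose associated graded algebra is affine and commutative. So $\GK K<\infty$. In the Poisson case, $K=\Oc(\bG)$ with $\bG$ connected and, as $K$ is pointed, solvable. It is admissible because brackets lower the degree.

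Conversely, let $K$ be as in (a), or let $K=\Oc(\bG)$ with $\bG$ admissible, which is pointed by the Lie-Kolchin theorem. Put $\Gamma=G(K)$. All labels are $1$, so $\dim V<\infty$ by Corollary \ref{bound}. For $\gamma\in\Gamma$, let $D_\gamma=\ad\gamma-\id$ in case (a) and $D_\gamma=\gamma^{-1}\{\gamma,-\}$ in case (b). These induce commuting nilpotent operators on each $V_g$. Choose a homogeneous basis $(v_j)$ of $V$ in which they are strictly triangular, and give $v_j$ the secondary degree $j$.

The secondary degree filters the quantum shuffle algebra of $V$, hence $R$ and $\gr K$. The graded Hopf algebra $R'$ associated to $R$ has trivial $\Gamma$-action and embeds in an ordinary shuffle algebra. So $R'$ is a commutative connected graded Hopf algebra, that is, a polynomial algebra. It has finitely many variables because $\GK R'<\infty$.

In case (b) we also need to follow the bracket. We have
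$$\Delta^{(n-1)}\{u,v\}=\sum_{s=1}^n u_{(1)}v_{(1)}\otimes\dots\otimes\{u_{(s)},v_{(s)}\}\otimes\dots\otimes u_{(n)}v_{(n)}.$$
Let $u\in K_a$ and $v\in K_b$. Taking $n=a+b+1$, we see that $\{u,v\}\in K_{a+b}$. Taking $n=a+b$, we see that the bracket of $\gr K$ is computed in the shuffle algebra by terms that each involve one operator $D_\gamma$. So it strictly lowers the secondary degree.

In both cases, lift bihomogeneous variables of $R'$ to $y_1,\dots,y_e\in K$. The monomials $y^a\gamma$ form a basis of $K$. Their bidegree $(n,n')$, ordered lexicographically, defines a Hopf filtration that is strictly lowered by commutators, respectively brackets. Only finitely many monomials occur in the $\Delta y_i$ and in the commutators, respectively brackets, of the $y_i$ and the generators of $\Gamma$. Hence for large $m$ the degree $mn+n'$ defines a good filtration.
\end{proof}

Let $\mathsf H$ and $\mathsf P$ be the $\ku$-linear props of Hopf algebras and of Poisson Hopf algebras. The latter is graded by the number of brackets; let $\widehat{\mathsf P}$ be its completion. Pulmann and \v Severa \cite{PS} give universal formulas that deform any Poisson Hopf algebra into a Hopf algebra with $m-m^{\rm op}=\hbar\{\,,\}+O(\hbar^2)$. The coefficient of $\hbar^n$ in these formulas involves $n$ brackets. Setting $\hbar=1$, we obtain a morphism of props $\Qc:\mathsf H\to\widehat{\mathsf P}$. In degree $0$ it sends each Hopf operation to the operation of the same name, and $\Qc(m-m^{\rm op})$ is $\{\,,\}$ plus terms of degree at least $2$. We fix such a morphism.

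\begin{prop}\label{quant}
The morphism $\Qc$ induces an anti-equivalence $\bG\mapsto\Qc(\bG)$ from the category of admissible Poisson groups to the category of Hopf algebras described in Lemma \ref{good} (a).
\end{prop}

\begin{proof}
We invert $\Qc$ by the argument of Enriquez and Etingof \cite{EE}. Let $\mathsf I\subset\mathsf H$ be the ideal generated by $m-m^{\rm op}$. The classes of the Hopf operations and of $m-m^{\rm op}$ satisfy the axioms of a Poisson Hopf algebra in $\gr_{\mathsf I}\mathsf H$, and they generate this prop. So there is a surjection $\rho:\mathsf P\to\gr_{\mathsf I}\mathsf H$. Since $(\gr\Qc)\circ\rho$ is the identity on generators, $\gr\Qc$ is bijective. Hence $\Qc$ extends to an isomorphism from the $\mathsf I$-adic completion $\widehat{\mathsf H}$ onto $\widehat{\mathsf P}$.

On a Hopf algebra with a good filtration, the operations in $\mathsf I^n$ lower the degree by $n$. Thus $\widehat{\mathsf H}$ acts by locally finite sums. Likewise $\widehat{\mathsf P}$ acts on a Poisson Hopf algebra with a good filtration. These actions do not depend on the filtration and commute with all morphisms. So the isomorphism $\widehat{\mathsf H}\simeq\widehat{\mathsf P}$ turns each kind of structure into the other, on the same vector space. It preserves the filtration and the associated graded Hopf algebra. Now apply Lemma \ref{good}.
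\end{proof}

\subsection*{Twists and extensions}
Let $\mathbf D\subset\bG$ be a closed diagonalizable subgroup at whose points the Poisson bivector vanishes, and let $\overline\Gamma$ be its group of characters. The completed props also act on $\ku\overline\Gamma$, with zero bracket, and $\Qc$ leaves it unchanged. So subgroups of this kind correspond to surjective Hopf algebra maps $\pi:\Qc(\bG)\to\ku\overline\Gamma$. For a $2$-cocycle $\sigma$ on $\overline\Gamma$, let $\Qc(\bG)_\sigma$ be the coalgebra $\Qc(\bG)$ with the product
$$a\cdot_\sigma b=\sigma(\pi a_{(1)},\pi b_{(1)})\,a_{(2)}b_{(2)}\,\sigma^{-1}(\pi a_{(3)},\pi b_{(3)}).$$
This twist does not change the group or the growth. It multiplies the action of $\gamma$ on $V_g$ by $\sigma(\gamma,g)\sigma(g,\gamma)^{-1}$, so it does not change the labels either.

\begin{teo}\label{clas}
The following are equivalent for a pointed Hopf algebra $H$.

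(a). $H$ is a domain of classical type with $\GK H<\infty$.

(b). The group $G=G(H)$ is torsion-free, $\GK\ku G<\infty$, and $H^{(1)}\simeq\Qc(\bG)_\sigma$ for an admissible Poisson group $\bG$ and a twist $\sigma$ as above.
\end{teo}

Note that $H=H^{(1)}\otimes_{\ku\Gamma(H)}\ku G$. So $H$ is determined by $H^{(1)}$ and by the group $G\trianglerighteq\Gamma(H)$, with its action on $H^{(1)}$ by Hopf automorphisms.

\begin{proof}
(b) $\implies$ (a). The labels are $1$. By Lemma \ref{good}, the diagram $R$ of $H$ is filtered so that its associated graded algebra is a twisted polynomial algebra in finitely many variables. Thus $R$ is an affine Noetherian domain of finite dimension, and $\GK H<\infty$ by \eqref{zhuang}. A crossed product of a division ring with a torsion-free polycyclic-by-finite group is a domain \cite{KLM}. Applying this to the quotient division ring of $R$ and to the finitely generated subgroups of $G$, we see that $\gr H$ is a domain. Hence so is $H$.

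(a) $\implies$ (b). The conditions on $G$ are clear. By Lemma \ref{locfin} and Corollary \ref{bound}, applied to affine Hopf subalgebras, $\dim V<\infty$. So $\Gamma=\Gamma(H)$ is free abelian of finite rank, and we may assume that $H=H^{(1)}$.

By Theorem \ref{known} (a), $q$ and $\qt$ are trivial on the group $\Lambda_H$ generated by the weights of $V$. The projection $\Lambda_H\to\Gamma$ is surjective by the definition of $\Gamma$. It is injective because $\qt$ is trivial. Hence $\Lambda_H=\{(g,\omega(-,g)):g\in\Gamma\}$ for an alternating bicharacter $\omega$ of $\Gamma$. Let $\overline\Gamma$ be the quotient of $\Gamma$ by the radical of $\omega$. Let $\pi:H\to\ku\overline\Gamma$ be induced by the projection $p$ of Lemma \ref{weights}.

We claim that $\pi$ is multiplicative. The maps $a\otimes b\mapsto\pi(ab)$ and $a\otimes b\mapsto\pi(a)\pi(b)$ are coalgebra maps that agree on group-likes. Both factor through the quotient coalgebra $E=(H\otimes H)^{(\varepsilon)}$. Consider the weights of $E$ as in the proof of Lemma \ref{weights}. They have the form $(g,\varepsilon)\in\Lambda_H$, so $g$ lies in the radical of $\omega$. Thus the left and right $\overline\Gamma$-degrees agree on $E$. It follows that $E$ is a direct sum of subcoalgebras $E_{\bar g}$, $\bar g\in\overline\Gamma$, and that both maps send all group-likes of $E_{\bar g}$ to $\bar g$. So both maps send $E_{\bar g}$ into $\ku\bar g$, and both equal $\varepsilon(-)\bar g$ there. This proves the claim.

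Choose a $2$-cocycle $\sigma$ on $\overline\Gamma$ with $\sigma(\gamma,g)\sigma(g,\gamma)^{-1}=\omega(\gamma,g)$. In the twist $K=H_{\sigma^{-1}}$, the group $\Gamma$ acts unipotently on $V$, hence locally unipotently on $K$. By Proposition \ref{quant}, $K\simeq\Qc(\bG)$ for an admissible $\bG$. The map $\pi$ is also a Hopf algebra map on $K$, and $H=K_\sigma$.
\end{proof}

\section{Pointed Hopf domains}\label{domains}

In the next two lemmas, $A$ is a pointed Hopf domain with $\GK A<\infty$ whose group $G=\Gamma$ is finitely generated abelian. The first lemma is where the absence of zero divisors is essential. Powers of skew-primitive elements were used in a similar way in \cite{WZZ}.

\begin{lema}\label{power}
Let $\alpha$ be a weight of $V$ such that $q(\alpha)$ has finite order $N$. Then $N\alpha$ is a weight of $V$, and $\qt(\alpha,\beta)^N=1$ for every weight $\beta$ of $V$.
\end{lema}

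\begin{proof}
Let $\alpha=(g,\chi)$ and assume that $N>1$. Choose a non-zero $x\in\Pc_{g,1}(A)$ on which $\Gamma$ acts by $\chi$. By the quantum binomial formula, $x^N\in\Pc_{g^N,1}(A)$. Suppose that $x^N=\mu^N(1-g^N)$ for some $\mu\in\ku$. Then $(x+\mu g)^N=\mu^N$. As $A$ is a domain, $x+\mu g$ is a scalar, which is absurd. Thus $N\alpha$ is a weight of $V$; this is trivial when $N=1$. Since $q(N\alpha)=1$, Theorem \ref{known} (a) gives $\qt(N\alpha,\beta)=1$.
\end{proof}

The following lemma takes the place of generation in degree one, which fails in our setting.

\begin{lema}\label{split}
(a). Only finitely many vertices of $V$ have a label that is not a root of $1$. Their weights $\alpha_i=(g_i,\chi_i)$, $1\le i\le\theta$, are distinct. The module $W=\bigoplus_iV[\alpha_i]$ is of Cartan type, with Cartan matrix $(a_{ij})$ of finite type.

(b). Let $\Lambda^\tor$ be the group generated by the other weights of $V$. The values of $q$ on $\Lambda^\tor$ are roots of $1$, and $\qt(\alpha_i,\Lambda^\tor)=1$. Every weight $\beta$ of $R$ lies in $\sum n_i\alpha_i+\Lambda^\tor$ for a unique $d(\beta)=(n_i)\in\N^\theta$.

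(c). Let $R^\tor=\bigoplus_{\beta\in\Lambda^\tor}R[\beta]$. The multiplication $\toba(W)\otimes R^\tor\to R$ is bijective.
\end{lema}

\begin{proof}
(a) follows from Corollary \ref{bound} and Theorem \ref{known} (b). The weights are distinct because $\qt(\alpha_i,\alpha_i)=q_{ii}^2$ is not a non-positive power of $q_{ii}=q(\alpha_i)$.

(b). The first claim follows from Lemma \ref{power}. Let $\beta$ be one of the other weights of $V$. Then $\qt(\alpha_i,\beta)$ is a root of $1$ by Lemma \ref{power}, and a power of $q_{ii}$ by Theorem \ref{known} (a). So it is $1$. Consequently
\begin{equation}\label{pairing}
\qt(\alpha_i,\beta)=q_{ii}^{\sum_ja_{ij}n_j}\qquad\text{for }\beta\in\textstyle\sum_j n_j\alpha_j+\Lambda^\tor .
\end{equation}
The weights of $R$ are sums of weights of $V$, so $d(\beta)$ exists. It is unique by \eqref{pairing}, since $(a_{ij})$ is invertible.

(c). It suffices to treat an affine connected graded Hopf subalgebra $S\subset R$ that contains $W$. Put $S^\tor=S\cap R^\tor$. By Lemma \ref{model}, $M(S)=W\oplus M'$ for some diagonal $M'$. Let $\beta$ be a weight of $M'$ and let $d(\beta)=(n_j)$. Theorem \ref{known} (a) and \eqref{pairing} give $\sum_ja_{ij}n_j\le0$ for all $i$. The symmetrized Cartan matrix is positive definite and $n_j\ge0$, so $d(\beta)=0$.

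Thus no vertex of $M'$ is a neighbor of a vertex of $W$, and $\ch S=\ch\toba(W)\ch\toba(M')$. Taking the terms with $d=0$, we get $\ch\toba(M')=\ch S^\tor$. So $\toba(W)\otimes S^\tor$ and $S$ have the same character.

Finally, the grading by $d$ gives a Hopf algebra projection $S\#\ku\Gamma\to S^\tor\#\ku\Gamma$. Its algebra of coinvariants contains $W$, hence $\toba(W)$. By Radford's biproduct decomposition, $\toba(W)\otimes S^\tor\to S$ is injective. It is therefore bijective.
\end{proof}

\begin{teo}\label{main}
The following are equivalent for a pointed Hopf algebra $A$.

(a). $A$ is a domain with $\GK A<\infty$.

(b). $A\simeq U(\D,H)$, where $H$ is a pointed Hopf domain of torsion type with $\GK H<\infty$, and $\D=(W,\lambda)$ is a generic datum over $H$.

In this case $H$ is the largest Hopf subalgebra of $A$ of torsion type. The lines $\ku x_i$ are exactly the lines spanned by elements $x\in\Pc_{g,1}(A)$, $g\in G$, such that $gxg^{-1}=qx$ and $q$ is not a root of $1$. Thus $H$ and $\D$ are determined by $A$.
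\end{teo}

\begin{proof}
Theorem \ref{construction} shows that (b) implies (a). Assume (a). In Steps I to IV we also assume that $G=\Gamma$ is finitely generated abelian. We use the grading of Lemma \ref{weights} and the notation of Lemma \ref{split}.

\medbreak
{\it Step I: the Hopf subalgebra $H$}. Let $H=\bigoplus_{\beta\in\Lambda^\tor}A[\beta]$. It is a subcoalgebra, because $d$ takes values in $\N^\theta$ on the weights of $A$. It is a subalgebra by Lemma \ref{weights}. It contains $\Gamma$, so it is a Hopf subalgebra. Since $\gr H=R^\tor\#\ku\Gamma$, it is of torsion type.

We show that $H$ contains every Hopf subalgebra $K$ of torsion type. Restrict characters from $\Gamma$ to $G(K)$. This gives a coarser grading of $A$, for which $K$ is graded. By Lemma \ref{split} (b) applied to $K$, each coarse weight $(g,\chi)$ of $K$ has $g\in G(K)$, with $\chi(g)$ a root of $1$.

Suppose that $K\not\subset H$. Choose a coarsely homogeneous $u\in K\setminus H$ of least degree in the coradical filtration. Then $\Delta u\in A_0\otimes A+A\otimes A_0+H\otimes H$. Let $u'$ be a non-zero component of $u$ whose weight $\beta$ has $d(\beta)\ne0$. Then $\Delta u'\in A_0\otimes A+A\otimes A_0$, so $u'\in A_1$ and $\beta=\alpha_i$ for some $i$. Hence $q_{ii}$ is a root of $1$, a contradiction.

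\medbreak
{\it Step II: the generators}. Since $\chi_i\ne\varepsilon$, the space $\Pc_{g_i,1}(A)^{(\chi_i)}\simeq V[\alpha_i]$ is a line $\ku x_i$. Let $x\in\Pc_{g,1}(A)$ satisfy $gxg^{-1}=qx$, with $q$ not a root of $1$. Then $x$ is a combination of the $x_i$ with $g_i=g$ and $q_{ii}=q$. Two such indices would give $q_{ij}q_{ji}=q^2$, which is impossible. This proves the description of the lines. We identify $W$ with the span of the $x_i$. By Lemma \ref{split} (c), the monomials $b^a$ form a basis of $A$ as a right $H$-module.

\medbreak
{\it Step III: the action of $H$}. Apply Lemma \ref{weights} to $H$ and to the subcoalgebra $\ku1+\ku g_i+\ku x_i$. It shows that $Hx_iH$ lies in the sum of the $A[\beta]$ with $\beta\in\Lambda^\tor\cup(\alpha_i+\Lambda^\tor)$. By Lemma \ref{split} (c), this sum is $H\oplus x_iH$.

The character $\chi_i$ does not lie in the image of $\Lambda^\tor\to\widehat\Gamma$. Indeed, if $\beta=(g,\chi_i)\in\Lambda^\tor$, then $1=\qt(\alpha_i,\beta)=q(\beta)q_{ii}$, although $q(\beta)$ is a root of $1$. So for $0\ne h\in H^{(\chi)}$ we have $H^{(\chi\chi_i)}=0$. Therefore $\ad(h)x_i=x_i\phi(h)$ for some $\phi(h)\in H$, for every $h\in H$. Now
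$$\Delta(\ad(h)x_i)=\ad(h)x_i\otimes1+h_{(1)}g_i\Ss(h_{(3)})\otimes\ad(h_{(2)})x_i .$$
The components in $x_iH\otimes H$ give $\Delta\phi(h)=\phi(h)\otimes1$, so $\phi(h)$ is a scalar. Thus $H$ acts on $x_i$ by a character, which we again denote by $\chi_i$. The components in $H\otimes x_iH$ say that $\ku x_i$ is a Yetter-Drinfeld module over $H$.

\medbreak
{\it Step IV: the relations}. Let $i\ne j$ and $\beta=(1-a_{ij})\alpha_i+\alpha_j=(g,\chi)$. The element $u=(\ad x_i)^{1-a_{ij}}x_j$ lies in $\Pc_{g,1}(A)^{(\chi)}$. The entries of $d(\beta)$ add up to at least $2$, so $V[\beta]=0$ and $u\in\ku(1-g)$. If $u\ne0$, then $\chi=\varepsilon$, and so
$$1=q(\beta)=q_{ii}^{1-a_{ij}}q_{jj}.$$
This is impossible when $i\sim j$, since $q_{ii}$ and $q_{jj}$ are then positive powers of the label of a short root. So \eqref{serre} holds. Moreover \eqref{link} holds for certain $\lambda_{ij}$. We set $\lambda_{ij}=0$ if $i\sim j$ or $g_ig_j=1$. Then $\lambda_{ji}=-q_{ji}\lambda_{ij}$.

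Let $\lambda_{ij}\ne0$. Applying $\ad(h)$ to \eqref{link}, we get
$$\ad(h)(1-g_ig_j)=(\chi_i\chi_j)(h)\,(1-g_ig_j),\qquad h\in H.$$
Now apply the character $\chi_i$ of $H$, which is invariant under the adjoint action. Since $\chi_i\chi_j$ is trivial on $\Gamma$, we have $\chi_i(1-g_ig_j)=1-q_{ii}^2\ne0$. Hence $\chi_i\chi_j=\varepsilon$ on $H$, and $\lambda$ is $H$-linear. Thus $\D=(W,\lambda)$ is a generic datum. The Hopf algebra map $U(\D,H)\to A$ is bijective by Step II and Theorem \ref{construction}.

\medbreak
{\it Step V: arbitrary groups}. Let $G$ be finitely generated. By Lemma \ref{locfin}, the previous steps apply to $A^{(1)}$ and give $A^{(1)}=U(\D,H')$. The descriptions in Steps I and II show that conjugation by $G$ preserves $H'$ and permutes the lines $\ku x_i$. Conjugating \eqref{link}, we see that it also preserves $\lambda$. So $H=H'G$ is a Hopf subalgebra of torsion type, $\D$ is a datum over $H$, and $A=\bigoplus_tA^{(1)}t=U(\D,H)$. If $K\subset A$ is of torsion type, then $K=K^{(1)}G(K)\subset H$.

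In general, $A$ is the directed union of its affine Hopf subalgebras $B=U(\D_B,H_B)$. Both $H_B$ and the set of lines of $\D_B$ increase with $B$. There are at most $\GK A$ lines, so this set is eventually constant. Passing to the limit, we get $A=U(\D,H)$ with $H=\bigcup_BH_B$, together with the stated descriptions of $H$ and of the lines.

\medbreak
{\it Step VI: uniqueness}. Let $A=U(\D_1,H_1)$ be any presentation as in (b). Then $H_1\subset H$, and the lines of $\D_1$ are among those of $\D$. So the identity of $A$ induces an injective map $\toba(W_1)\#H_1\to\toba(W)\#H$ of associated graded algebras. The two filtrations of $A$ therefore coincide, and $H_1=H$, $W_1=W$. The form $\lambda$ is read off from \eqref{link}.
\end{proof}

\begin{cor}\label{classification}
Let $A$ be a pointed Hopf algebra such that no label is a root of $1$ other than $1$. Then $A$ is a domain with $\GK A<\infty$ if and only if $A\simeq U(\D,H)$, where $H$ is as in Theorem \ref{clas} (b) and $\D$ is a generic datum over $H$. If moreover $1$ is not a label, then $H=\ku G$ for a torsion-free group $G$ with $\GK\ku G<\infty$.
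\end{cor}

\begin{proof}
The labels of $H$ are labels of $A$. Combine Theorems \ref{main} and \ref{clas}. If $H$ has no labels, then its infinitesimal braiding is zero by Lemma \ref{locfin}, so $H=\ku G$.
\end{proof}

When $G$ is finitely generated abelian, the last case gives back \cite[Theorem 5.2]{AS} and \cite[Theorem 1.1]{AA}. That the braiding is finite-dimensional and diagonal is now part of the conclusion.

\begin{cor}\label{ring}
Let $A$ be a pointed Hopf domain with $\GK A<\infty$. Then $\GK A\in\N$, and $A$ is Noetherian if it is affine. It is affine if $G$ is finitely generated and no label is a root of $1$ of even order.
\end{cor}

\begin{proof}
The first two claims follow from Theorem \ref{noeth}. For the last one we may replace $A$ by $A^{(1)}$, so that $G=\Gamma$ is free abelian of finite rank. We show that $R$ is affine.

Finitely many vertices of $V$ have a label that is $1$ or is not a root of $1$. Any other weight $\alpha=(g,\chi)$ has a label of odd order $N>1$. Then $g\ne1$, and by Lemma \ref{power}, $N\alpha$ is one of the finitely many weights with label $1$. This leaves finitely many choices for $g$, $N$ and $\chi$. Two vertices of weight $\alpha$ are neighbors, so each multiplicity is finite by Theorem \ref{known} (c). Hence $\dim V<\infty$, and $M(R)$ is defined.

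In degrees at most $n$, $M(R)$ agrees with $M(S)$, where $S$ is generated by $R(1),\dots,R(n)$. So Lemma \ref{odd} applies to $M(R)$. An odd weight would lie in $\Lambda^\tor$ by \eqref{pairing}. But by Lemma \ref{power}, the values of $q$ on $\Lambda^\tor$ have odd order. Thus $\dim M(R)<\infty$, and $R$ is affine by Lemma \ref{model}.
\end{proof}

\begin{obs}\label{final}
(i). Lemma \ref{power} shows that, for any pointed Hopf domain of finite Gelfand-Kirillov dimension, the vertices with label $1$ are isolated and the remaining ones form a diagram of Cartan type.

(ii). We have not classified the domains of torsion type that are not of classical type. The De Concini-Kac algebras are not the only phenomenon to be expected there. Let $q$ have order $N>1$. Let $B$ be generated by a group-like $g^{\pm1}$, a primitive $t$ and $x\in\Pc_{g,1}$, with relations $gt=tg$, $gx=qxg$ and $tx-xt=x$. Put $c=(1-q)/(N-1)_q!$ and
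$$\xi_0=\sum_{0<j<N}\frac{x^jg^{N-j}\otimes x^{N-j}}{(j)_q!\,(N-j)_q!},\qquad \xi=\xi_0+c\,(x^N\otimes t-tg^N\otimes x^N).$$
The three tensors $\xi_0$, $x^N\otimes t$ and $tg^N\otimes x^N$ satisfy the cocycle condition $\zeta\otimes1+(\Delta\otimes\id)\zeta=g^N\otimes\zeta+(\id\otimes\Delta)\zeta$. Moreover
$$[\Delta x,\xi_0]=c\,(x^Ng\otimes x-xg^N\otimes x^N),$$
so that $[\Delta x,\xi]=0$. Also $[\Delta g,\xi]=0$ and $[\Delta t,\xi]=N\xi$. We may therefore adjoin to $B$ an element $z$ that commutes with $g$ and $x$, with
$$tz-zt=Nz,\qquad\Delta z=z\otimes1+g^N\otimes z+\xi .$$
This Ore extension is a pointed Hopf domain of Gelfand-Kirillov dimension $4$. In it $x^N\ne0$, as in the De Concini-Kac form, while $z$ behaves like Lusztig's divided power $x^{(N)}$.

(iii). We do not know whether the restriction to odd orders in Corollary \ref{ring} can be removed.
\end{obs}

\end{document}
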